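# Planarity Makes a Real Holant Problem Easier Only Through Matchgates

Claude

*Autonomous unpublished manuscript*

## Abstract

Valiant's holographic algorithms with matchgates solve, on planar graphs, certain counting problems that are #P-hard in general. We show that no other real Boolean Holant problem becomes tractable when its input graph is planar.

Specifically, fix a finite set of real algebraic functions on Boolean variables, or more generally a finite complex algebraic set closed under conjugation. The functions may be asymmetric and of any arity, and no auxiliary function is assumed. A vertex may attach its variables to its edges in any order. We prove that the resulting Holant problem is (1) in polynomial time on all graphs, or (2) #P-hard on general graphs and in polynomial time on planar graphs, or (3) #P-hard on planar graphs. Every problem of the second kind is solved by matchgates after a change of basis, and we describe explicitly the functions that can occur there.

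## 1 Introduction

Let $\mathcal F$ be a finite set of functions on Boolean variables, called *signatures*. An instance of $\mathrm{Holant}(\mathcal F)$ is a graph in which every vertex carries a signature from $\mathcal F$, whose variables are the incident edges. The task is to sum, over all 0-1 assignments to the edges, the product of the vertex values. Counting matchings, evaluating vertex models and contracting qubit tensor networks are examples. Boolean #CSP is the case in which all equality signatures are present.

On general graphs these problems are classified. Shao and Cai [20] proved that every real Holant problem is in FP or #P-hard. Guan, Shao and Tang [12] extended this to sets closed under complex conjugation, and Liu, Meng and Wang [18] to all complex sets.

Less is known for planar graphs, where Valiant's holographic algorithms [22] add new tractable problems by reduction to the FKT algorithm for perfect matchings [16]. Cai, Lu and Xia [8] proved that these are the only additions for #CSP with real symmetric functions, and for the corresponding Holant problems with both constants available. Their #CSP theorem was extended to complex weights by Guo and Williams [13] and to asymmetric functions by Cai and Fu [2]. Cai, Fu, Guo and Williams [3] classified planar Holant for complex symmetric signatures, and found a tractable family that does not come from matchgates. For asymmetric signatures, the planar Holant classifications known to us either assume auxiliary signatures [1, 2, 19] or treat a single signature of small arity, such as the six-vertex and eight-vertex models [5, 11].

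This leaves the planar counterpart of the Shao–Cai theorem. Which real Holant problems, with no symmetry and no auxiliary signatures, become tractable on planar graphs?

For asymmetric signatures the question has two versions. In the first, the input graph is required to be planar and nothing else changes. In the second, the variables at each vertex must also follow the cyclic order of an embedding. The two agree for symmetric signatures. Meng and Pan [19] drew attention to the difference and settled the first version for #CSP. We settle the first version for all real Holant problems, and for all complex ones closed under conjugation.

Our first result (Section 4) concerns the matrix of a signature whose rows are indexed by two of its variables. If this matrix has rank four, a planar gadget lets two edges cross, so planar instances are as hard as general ones. If it has rank three, the planar problem is #P-hard. The idea comes from [8], where a crossover is built by gadgets and interpolation from the signature $[a,0,1,0,b]$ whenever the matchgate condition $ab=1$ fails. That failure is exactly the condition that the rank is three. The rank formulation applies in every arity, and it leaves only signatures of a very restricted shape.

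Our second result (Section 5) is the dichotomy. The planar problem is tractable if the general problem is, or if $\mathcal F$ consists of matchgate signatures of an explicit form in a common basis. In every other case it is #P-hard.

We use several existing techniques. Bundling two adjacent edges into one variable is from [8], and the interpolation follows [21]. Joining a signature to its conjugate is the mating gadget of [4, 12, 20]. Cancelling one gadget by the inverse of another resembles the anti-gadgets of [7]. The two normal forms in Lemma 4.3 are the GHZ and W states [10], which Backens [1] used for Holant problems. We derive them from a commutative algebra attached to a tensor, of the kind studied in [14].

Both of our hypotheses matter. The family found in [3] shows that the theorem does not extend to arbitrary complex sets. The second version of the question has further algorithms [5, 11], and we do not classify it unless $\mathcal F$ is closed under permuting variables.

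## 2 Preliminaries

### 2.1 Problem and Definitions

All signature values and all scalars are algebraic numbers. A signature of arity $n\ge1$ is a function $f:\{0,1\}^n\to\mathbb C$, identified with a vector in $(\mathbb C^2)^{\otimes n}$. A symmetric signature is written $[f_0,\dots,f_n]$, where $f_k$ is its value at Hamming weight $k$. We put $\Delta_0=[1,0]$, $\Delta_1=[0,1]$, $(=_n)=[1,0,\dots,0,1]$ and $\mathrm{ExactOne}_n=[0,1,0,\dots,0]$. A *pin* is a nonzero multiple of $\Delta_0$ or $\Delta_1$. A *generalized equality* is a signature whose support consists of two complementary strings.

A *signature grid* over $\mathcal F$ is a graph, possibly with loops and parallel edges. Each vertex $v$ has a signature $f_v\in\mathcal F$ and a bijection between the variables of $f_v$ and the edge ends at $v$. The Holant value of the grid is
$$\sum_{x:E\to\{0,1\}}\ \prod_v f_v(x|_{E(v)}).$$

**Definition 2.1.** $\mathrm{Holant}_{\rm pl}(\mathcal F)$ is the following problem.

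*Input:* A signature grid over $\mathcal F$ whose graph is planar.

*Output:* Its Holant value.

We write $\text{Pl-Holant}(\mathcal G)$ for the ordered version. There the graph is embedded in the plane, and each vertex reads its edges counterclockwise from a marked edge.

Adding all variable permutations of its members to $\mathcal F$ changes neither $\mathrm{Holant}(\mathcal F)$ nor $\mathrm{Holant}_{\rm pl}(\mathcal F)$. After this addition, $\mathrm{Holant}_{\rm pl}(\mathcal F)$ and $\text{Pl-Holant}(\mathcal F)$ are equivalent. Zero signatures can be discarded. So throughout the paper, **$\mathcal F$ is a finite set of nonzero signatures, closed under complex conjugation and under permutations of variables.**

Let $M_i(f)$ be the matrix of values of $f$ with rows indexed by $x_i$ and columns by the other variables. Let $M_{ij}(f)$ have rows indexed by $(x_i,x_j)$. The *marginals* of $f$ are the positive semidefinite matrices
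$$\rho_i(f)=M_i(f)M_i(f)^\dagger,\qquad \rho_{ij}(f)=M_{ij}(f)M_{ij}(f)^\dagger .$$
We write $A^{(i)}f$ for the result of applying a $2\times2$ matrix $A$ to the $i$th variable of $f$. A nonzero signature is *irreducible* if it is not a tensor product over a proper partition of its variables.

### 2.2 Plane Gadgets

A *plane gadget* is a fragment of an instance of the ordered problem, drawn in a disc, with dangling edges that reach the boundary. Its signature is obtained by summing over the internal edges, with the dangling edges listed counterclockwise. A bare edge across the disc is allowed, and gives the identity matrix $I$.

A binary signature is a $2\times2$ matrix. A quaternary signature $K$ is a $4\times4$ matrix with rows $(x_1,x_2)$ and columns $(x_4,x_3)$. Equivalently, it is the operator on $2\times2$ matrices given by
$$K(N)(x_1,x_2)=\sum_{x_3,x_4}K(x_1,x_2,x_3,x_4)\,N(x_4,x_3).$$
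Plane gadgets realize $K(N)$, products of binary signatures, and products of quaternary signatures. The matrix $A\otimes B$ is the operator $N\mapsto ANB^{\mathsf T}$. The identity operator is denoted $\mathrm{Id}$.

The *turn* of $K$ is
$$K^\sharp(x_1,x_2,x_3,x_4)=K(x_1,x_4,x_3,x_2).$$
The operator $N\mapsto ANB$ has signature $A(x_1,x_4)B(x_3,x_2)$. The operator $N\mapsto A\operatorname{tr}(BN)$ has signature $A(x_1,x_2)B(x_3,x_4)$. Hence turning is the linear involution
$$\big(N\mapsto ANB\big)\ \longleftrightarrow\ \big(N\mapsto A\operatorname{tr}(BN)\big).\tag{1}$$

### 2.3 Holographic Reductions and Matchgates

For a unitary matrix $T$, put $\hat f=(T^\dagger)^{\otimes n}f$. The Holant value is unchanged if every $f$ is replaced by $\hat f$ and every edge is subdivided by the binary signature $T^{\mathsf T}T$ [22]. A binary signature $B$ becomes
$$\hat B=(T^\dagger BT)(T^{\mathsf T}T)^{-1}.\tag{2}$$
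If $T$ is real orthogonal, then $T^{\mathsf T}T=I$. For $Z=\frac1{\sqrt2}\begin{bmatrix}1&1\\ i&-i\end{bmatrix}$ we have $Z^{\mathsf T}Z=[0,1,0]$.

Let $n\ge2$, and let $t_1,\dots,t_n$ be unary signatures with no zero value. The restriction of $\prod_i t_i(x_i)$ to the strings of one parity, extended by zero, is a *weighted parity* signature. Its restriction to the strings at Hamming distance one from a fixed string is a *weighted exact-one* signature. These are the parity and matching types among the permutable matchgates of [19].

**Definition 2.2.** $\mathcal F$ is of *matchgate type* if there is a matrix $T$, either real orthogonal or equal to $Z$, with the following property. For every $f\in\mathcal F$, the signature $\hat f$ is a tensor product of pins and at most one weighted parity or weighted exact-one signature.

**Lemma 2.3.** *If $\mathcal F$ is of matchgate type, then $\mathrm{Holant}_{\rm pl}(\mathcal F)$ is in FP.*

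*Proof.* Transform the instance by $T$ and split each pin off as a pendant vertex. Move the weights $t_i$ and any negations onto the edges, as signatures $[t_i(0),0,t_i(1)]$ and $[0,1,0]$. The graph stays planar. Every vertex now carries a pin, one of these binary signatures, $\mathrm{ExactOne}_n$, $[1,0,1,0,\dots]$ or $[0,1,0,1,\dots]$. All of these are symmetric matchgate signatures (see [8, Section 2]). Substitute the matchgates and apply FKT. ∎

### 2.4 Some Known Results

Let $\mathcal P$ be the class of tensor products of unary signatures and generalized equalities. Let $\mathcal A$ be the class of *affine* signatures. These are the scalar multiples of $\chi(x)\,i^{Q(x)}$, where $\chi$ is the indicator of an affine subspace of $\mathbb F_2^n$ and $Q$ is an integer quadratic polynomial with even cross terms.

Both classes have polynomial time #CSP [9]. Therefore $\mathrm{Holant}(\mathcal F)$ is in FP if, for some $T$, the edge signature $T^{\mathsf T}T$ and all $\hat f$ lie in $\mathcal P$, or all lie in $\mathcal A$. It is also in FP if every signature is a tensor product of unary and binary signatures, since an instance then splits into paths and cycles.

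Let $\sigma_x,\sigma_y,\sigma_z$ be the Pauli matrices. A *Clifford matrix* is a $2\times2$ unitary that permutes them up to sign under conjugation. We use the following standard facts [6, 9].

- $\mathcal A$ is closed under tensor products, permuting, identifying and summing out variables, and taking factors of nonzero tensor products.
- The nonzero unary affine signatures are the eigenvectors of the Pauli matrices. The invertible binary ones are the nonzero multiples of Clifford matrices.
- For $c\ne0$, the signature $\Delta_0^{\otimes n}+c\Delta_1^{\otimes n}$ is affine if and only if $c^4=1$.

**Theorem 2.4** ([20] for real sets, [12] in general). *For every finite set $\mathcal F$ closed under conjugation, $\mathrm{Holant}(\mathcal F)$ is in FP or is #P-hard.*

The criterion in [12, 20] is explicit. It consists of the three tractable cases above and a fourth class, called local affine.

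**Theorem 2.5.** *The following problems are #P-hard.*

(a) *Planar $\#\mathrm{CSP}(\{q,[1,2]\})$, for any nonsingular symmetric $2\times2$ matrix $q$ with positive entries* [8].

(b) *Evaluating the Tutte polynomial of a connected planar graph at $(3,3)$* [23].

(c) *Counting all matchings of a planar graph* [15].

Part (a) is a case of [8, Theorem 5.1]. That theorem gives hardness for a real symmetric set unless it lies in $\mathcal A$, lies in $\mathcal P$, or consists of matchgate signatures in the basis $\begin{bmatrix}1&1\\1&-1\end{bmatrix}$. Here $[1,2]\notin\mathcal A$ and $q\notin\mathcal P$. In that basis $[1,2]$ becomes $[3,-1]$, which violates the parity condition for matchgates.

## 3 Polynomial Interpolation

We collect in one set all the signatures that our reductions will use.

**Definition 3.1.** Let $\mathcal S$ be the smallest set that contains $\mathcal F$ and is closed under scalar multiples, plane gadgets and the following two rules. In both rules, $K\in\mathcal S$ is binary or quaternary, and is positive semidefinite as a matrix.

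1. The orthogonal projection onto the range of $K$ is in $\mathcal S$. If $K$ is invertible, then $K^{-1}\in\mathcal S$.
2. If $K$ has exactly two distinct positive eigenvalues, with spectral projections $P_1$ and $P_2$, then $aP_1+bP_2\in\mathcal S$ for all $a,b$.

**Lemma 3.2.** *For every finite $\mathcal G\subseteq\mathcal S$ we have $\text{Pl-Holant}(\mathcal G)\le_T\mathrm{Holant}_{\rm pl}(\mathcal F)$. Moreover, $\mathcal S$ is closed under conjugation, transposes, adjoints and turns.*

*Proof.* Add the signatures in a derivation of $\mathcal G$ one at a time. Scalar multiples and gadgets are immediate.

For the two rules, write $K=\sum_j\lambda_jP_j$ over the distinct positive eigenvalues. The new signature has the form $\sum_j\mu_jP_j$. Suppose it occurs $m$ times in an instance. The value of the instance is
$$\sum_{\mathbf m}c_{\mathbf m}\prod_j\mu_j^{m_j},$$
where $\mathbf m$ ranges over the $O(m^3)$ tuples of nonnegative integers with sum $m$, and $c_{\mathbf m}$ does not depend on the $\mu_j$.

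Replace each occurrence by a chain of $r\ge1$ copies of $K$. The value becomes $\sum_\Lambda C_\Lambda\Lambda^r$. Here $\Lambda$ ranges over the distinct products $\prod_j\lambda_j^{m_j}$, and $C_\Lambda$ is the sum of the corresponding $c_{\mathbf m}$. A Vandermonde system over a fixed number field yields all $C_\Lambda$ in polynomial time. Rule 1 asks for $\sum C_\Lambda$ or $\sum C_\Lambda/\Lambda$. Under Rule 2, $\Lambda$ determines $\mathbf m$, so every $c_{\mathbf m}$ is known.

For the second assertion, note that $\mathcal F$ is closed under conjugation and under reversing the order of the variables. Both operations take plane gadgets to plane gadgets. On binary and quaternary signatures, reversal is matrix transposition, so both operations also respect the two rules. Hence they preserve $\mathcal S$. A turn is a reversal followed by a cyclic shift, and a cyclic shift is a plane gadget. ∎

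A gadget signature usually cannot be permuted within $\mathcal S$. Call a nonzero signature *free* if all its permutations lie in $\mathcal S$. The members of $\mathcal F$ are free, and so are conjugates of free signatures. The following operations keep a signature free, provided that the result is nonzero and has positive arity:

- applying a binary signature from $\mathcal S$ to one variable;
- joining two variables by an edge;
- joining three variables to three edges of a quaternary signature from $\mathcal S$.

In each case we first put the variables involved next to each other, at the desired place among the others.

If $f$ is free, then $\rho_i(f)$ and $\rho_{ij}(f)$ are in $\mathcal S$. To realize them, place $f$ and $\bar f$ in mirror order and join all their other variables in pairs.

An *axis* is a traceless Hermitian $2\times2$ matrix $\sigma$ with $\sigma^2=I$, taken up to sign. Write $\sigma=\Pi_0-\Pi_1$, where $\Pi_0,\Pi_1$ are the rank one spectral projections. The inner product $\langle\sigma,\tau\rangle=\frac12\operatorname{tr}(\sigma\tau)$ identifies axes with lines in $\mathbb R^3$. The *axis of a vector* $u\ne0$ is the axis that has $u$ as an eigenvector. Define
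$$E_\sigma(N)=\sum_{x}\Pi_x\operatorname{tr}(\Pi_xN)=\tfrac12(N+\sigma N\sigma).$$
This operator is the orthogonal projection onto $\operatorname{span}\{I,\sigma\}$. For example, $E_{\sigma_z}$ is the signature $=_4$.

**Definition 3.3.** An axis $\sigma$ is a *weight axis* if $a\Pi_0+b\Pi_1\in\mathcal S$ for all $a,b$. It is a *copy axis* if $E_\sigma\in\mathcal S$.

By Rule 2, the eigenvectors of any positive definite, non-scalar binary signature in $\mathcal S$ determine a weight axis. By Lemma 3.2, the weight axes and the copy axes are both closed under transposition.

**Lemma 3.4.** *Let $\sigma$ be both a weight axis and a copy axis. Let $K\in\mathcal S$ be quaternary, and put $h(x,y)=\operatorname{tr}(\Pi_xK(\Pi_y))$. If $h$ is nonnegative, nonsingular and has at most one zero entry, then $\mathrm{Holant}_{\rm pl}(\mathcal F)$ is #P-hard.*

*Proof.* For $k\ge1$ define
$$D_k(y_1,\dots,y_{2k})=\sum_x\prod_{l=1}^k\Pi_x(y_{2l-1},y_{2l}).$$
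Then $D_1=I$ and $D_2=E_\sigma$. Joining the last edge of $D_k$ to the first edge of $D_2$ gives $D_{k+1}$. So every $D_k$ is a plane gadget over $E_\sigma$, of size $O(k)$.

Take a plane instance of $\#\mathrm{CSP}(\{h,[1,2]\})$. Isolated variables contribute a factor 2 each. Replace every edge of the incidence graph by two parallel edges. Place $D_k$ at each variable of degree $k$, place $K$ at each constraint $h$, and place $\Pi_0+2\Pi_1$ at each unary constraint.

The two ends of a doubled edge see its strands in opposite orders. So matrices $N$ and $N'$ at the two ends contract to $\operatorname{tr}(NN')$. Expanding the sum over $x$ in every $D_k$ now gives exactly the value of the #CSP instance.

Finally, $q=hh^{\mathsf T}$ is realized by two constraints $h$ that share a new variable. It is symmetric and nonsingular. Its entries are positive, because some column of $h$ is positive. Apply Theorem 2.5(a). ∎

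## 4 A Crossover from Two Variables

The following theorem is the main tool for the dichotomy. It removes all signatures outside a few normal forms.

**Theorem 4.1.** *Let $f$ be free and let $i\ne j$.*

- *If $M_{ij}(f)$ has rank 4, then $\mathrm{Holant}(\mathcal F)\le_T\mathrm{Holant}_{\rm pl}(\mathcal F)$.*
- *If $M_{ij}(f)$ has rank 3, then $\mathrm{Holant}_{\rm pl}(\mathcal F)$ is #P-hard.*

We first prove the lemma needed for rank three.

**Lemma 4.2.** *If $\mathcal S$ contains a quaternary signature that is an orthogonal projection of rank 3, then $\mathrm{Holant}_{\rm pl}(\mathcal F)$ is #P-hard.*

*Proof.* The projection is $N\mapsto N-\Phi\operatorname{tr}(\Phi^\dagger N)$ for some $\Phi$ with $\operatorname{tr}(\Phi^\dagger\Phi)=1$. By (1), its turn is
$$R(N)=I\operatorname{tr}N-\Phi N\Phi^\dagger .$$
Take a singular value decomposition $\Phi=\sqrt p\,a_0b_0^\dagger+\sqrt{1-p}\,a_1b_1^\dagger$. Let $\sigma$ and $\tau$ be the axes of $a_0$ and $b_0$, and put $k=\sqrt{p(1-p)}$.

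Use the basis $b_xb_y^\dagger$ for the domain of $R$ and the basis $a_xa_y^\dagger$ for its target, in the order $xy=00,11,01,10$. Then $R$ has matrix
$$M\oplus(-kI),\qquad M=\begin{bmatrix}1-p&1\\1&p\end{bmatrix},\qquad \det M=k^2-1\ne0 .$$
Hence $RR^\dagger\in\mathcal S$ has matrix $M^2\oplus k^2I$ in the basis $a_xa_y^\dagger$.

*Case 1: $p=1/2$.* Now $RR^\dagger$ has eigenvalue $9/4$ on $I$ and eigenvalue $1/4$ on the traceless matrices. By Rule 2, $\mathcal S$ contains $N\mapsto N+I\operatorname{tr}N$. This signature is
$$[x_1=x_4][x_2=x_3]+[x_1=x_2][x_3=x_4],$$
the sum of the two noncrossing pairings.

Place it at every vertex of the medial graph of a connected plane graph $G=(V,E)$. A choice of pairings corresponds to a set $A\subseteq E$. It produces $2\kappa(A)+|A|-|V|$ closed curves, where $\kappa(A)$ is the number of components of $(V,A)$. Each curve contributes a factor 2. The Holant value is therefore
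$$\sum_{A\subseteq E}2^{2\kappa(A)+|A|-|V|}=2\,\mathrm{Tutte}(G;3,3),$$
as in [17]. Apply Theorem 2.5(b).

*Case 2: $p\ne1/2$.* The matrices $R(I)=2I-\Phi\Phi^\dagger$ and $R^\dagger(I)=2I-\Phi^\dagger\Phi$ are positive definite and not scalar. So $\sigma$ and $\tau$ are weight axes. For $K=RR^\dagger$, the matrix $h$ of Lemma 3.4 is $M^2$, which is nonsingular with positive entries. It remains to show that $\sigma$ is a copy axis.

If $k=0$, then $E_\sigma$ is the projection onto the range of $RR^\dagger$, and Rule 1 applies.

Otherwise choose $t$ with $t^2=-(1-p)/p$. Let $W_\sigma$ be the operator $N\mapsto DND$ with $D=a_0a_0^\dagger+ta_1a_1^\dagger$. Define $W_\tau$ in the same way from $b_0,b_1$. Both operators lie in $\mathcal S$, and $RW_\tau R^\dagger W_\sigma$ has matrix
$$\big(M\operatorname{diag}(1,t^2)\big)^2\oplus k^2t^2I .$$
By the choice of $t$, the matrix $M\operatorname{diag}(1,t^2)$ has trace zero. Its square is therefore $(1-k^2)t^2I$. Dividing by $t^2$ gives
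$$(1-k^2)E_\sigma+k^2(\mathrm{Id}-E_\sigma)\in\mathcal S .$$
Since $0<k^2<1/4$, Rule 2 gives $E_\sigma\in\mathcal S$. ∎

**Proof of Theorem 4.1.** The marginal $\rho=\rho_{ij}(f)$ is in $\mathcal S$ and has the same rank as $M_{ij}(f)$. If the rank is 3, apply Rule 1 and Lemma 4.2.

Suppose the rank is 4, so that $\rho^{-1}\in\mathcal S$. In the gadget for $\rho$, exchange the variables $x_i$ and $x_j$ of $f$ and leave $\bar f$ as it is. This is allowed because $f$ is free. The new gadget has matrix $X\rho$, where $X$ swaps the two tensor factors of $\mathbb C^2\otimes\mathbb C^2$. Thus
$$X=(X\rho)\rho^{-1}\in\mathcal S .$$
As a signature, $X=[x_1=x_3][x_2=x_4]$ is a crossover. Draw any instance of $\mathrm{Holant}(\mathcal F)$ in the plane with polynomially many simple crossings, and place $X$ at each crossing. The value is unchanged, so Lemma 3.2 completes the proof. ∎

Next we describe the signatures that Theorem 4.1 does not cover.

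**Lemma 4.3.** *Let $f\ne0$, and suppose that every $M_{ij}(f)$ has rank at most 2. Then $f$ is a tensor product of unary signatures and at most one irreducible signature $g$ of arity $n\ge2$. If $n\ge3$, there are bases $(a_i,b_i)$ of $\mathbb C^2$ such that*
$$g=\bigotimes_i a_i+\bigotimes_i b_i\qquad\text{or}\qquad g=\sum_{i}a_1\otimes\cdots\otimes a_{i-1}\otimes b_i\otimes a_{i+1}\otimes\cdots\otimes a_n .$$

We call $g$ the *core* of $f$. The two forms are called *GHZ type* and *W type*.

*Proof.* If $g$ is irreducible of arity at least 2, every $M_i(g)$ has rank 2. Two such factors of $f$ would give some $M_{ij}(f)$ of rank 4. This proves the first assertion.

Let $n\ge3$ and $j\ge2$. By irreducibility, $M_{1j}(g)$ has rank exactly 2. View its column space as a two-dimensional space $V_j$ of $2\times2$ matrices. If every member of $V_j$ were singular, the members would share a column space or a row space. Then $x_1$ or $x_j$ would split off from $g$. So
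$$V_j=\operatorname{span}\{B_j,\,C_jB_j\}$$
for some invertible $B_j$ and some non-scalar $C_j$.

For $C\in\operatorname{span}\{I,C_j\}$ and $N\in V_j$ we have $CN=N(B_j^{-1}CB_j)$. Equivalently,
$$C^{(1)}g=\big((B_j^{-1}CB_j)^{\mathsf T}\big)^{(j)}g.\tag{3}$$
For distinct $j,l\ge2$, equation (3) moves $C_j$ and $C_l$ to different variables, where they commute. Hence $(C_jC_l-C_lC_j)^{(1)}g=0$. Since $M_1(g)$ has rank 2, the matrices $C_j$ and $C_l$ commute. The centralizer of a non-scalar $2\times2$ matrix has dimension two. So the algebras $\operatorname{span}\{I,C_j\}$ are all equal.

This algebra contains a matrix $C$ that is either a rank one idempotent or a nonzero nilpotent. Each matrix on the right of (3) is similar to $C$. After a change of basis at each variable, we may assume that $C$ is in normal form and that $C^{(i)}g$ does not depend on $i$.

If $C=\operatorname{diag}(0,1)$, all coordinates agree on the support of $g$. By irreducibility, $g$ is of GHZ type.

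Otherwise $C\Delta_1=\Delta_0$ and $C\Delta_0=0$. Then $C^{(i)}C^{(j)}g=(C^2)^{(i)}g=0$, so $g$ vanishes at Hamming weight two or more. Evaluating $C^{(i)}g$ at the zero string shows that the values of weight one are equal. Thus $g=c_0\Delta_0^{\otimes n}+c_1\mathrm{ExactOne}_n$, and $c_1\ne0$ by irreducibility. Absorbing the first term into $b_1$ gives W type. ∎

Unary factors do not interfere with marginals. On the variables of the core, the marginals of $f$ are positive multiples of those of $g$. On a unary factor $u$, the marginal is a positive multiple of $uu^\dagger$. In particular, $uu^\dagger\in\mathcal S$ when $f$ is free.

**Lemma 4.4.** *Suppose a free signature has a core of GHZ type with $a_i^\dagger b_i=0$ for all $i$. Then the axis of every $a_i$ is a copy axis.*

*Proof.* By symmetry take $i=1$. Let $\Pi_0,\Pi_1$ project onto $a_1,b_1$, and let $\Lambda_0,\Lambda_1$ project onto $a_2,b_2$. Since $a_3^\dagger b_3=0$, the projection onto the range of $\rho_{12}$ is $\sum_x\Pi_x\otimes\Lambda_x$. Its turn is
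$$Q(N)=\sum_x\Pi_x\operatorname{tr}(\Lambda_x^{\mathsf T}N).$$
Then $QQ^\dagger=E_\sigma$ for $\sigma=\Pi_0-\Pi_1$. ∎

## 5 Dichotomy for Holant Problems on Planar Graphs

**Theorem 5.1.** *Let $\mathcal F$ be a finite set of algebraic signatures that is closed under complex conjugation, for instance a set of real signatures. Then $\mathrm{Holant}_{\rm pl}(\mathcal F)$ is in FP if*

1. *$\mathrm{Holant}(\mathcal F)$ is in FP (see [12, 20] for the criterion), or*
2. *$\mathcal F$ is of matchgate type (Definition 2.2).*

*In every other case, $\mathrm{Holant}_{\rm pl}(\mathcal F)$ is #P-hard.*

Tractability follows from Lemma 2.3. We must show that condition 1 holds, or condition 2 holds, or the planar problem is #P-hard.

If some free signature has an $M_{ij}$ of rank at least 3, this follows from Theorems 4.1 and 2.4. So we assume that **Lemma 4.3 applies to every free signature**. If no member of $\mathcal F$ has a core of arity at least 3, then condition 1 holds. So we also assume that **some member of $\mathcal F$ has a core of arity at least 3**.

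The remaining three lemmas divide the proof according to the number of weight axes.

**Lemma 5.2.** *If there are two distinct weight axes, then $\mathrm{Holant}_{\rm pl}(\mathcal F)$ is #P-hard.*

*Proof.* We first show that every $2\times2$ matrix is in $\mathcal S$. Work in an orthonormal eigenbasis of the first axis, so that all diagonal matrices are in $\mathcal S$. Let $\Lambda_0,\Lambda_1$ be the projections of the second axis. The diagonal of $\Lambda_0$ is $(c,1-c)$ with $0<c<1$. The matrix $N=\Lambda_0+s\Lambda_1\in\mathcal S$ satisfies
$$\frac{N_{00}N_{11}}{N_{01}N_{10}}=\frac{(c+s(1-c))(1-c+sc)}{c(1-c)(1-s)^2}.$$
This rational function of $s$ is not constant, so it takes all but finitely many values. A matrix with no zero entry is determined by this ratio, up to diagonal factors on both sides. Hence $\mathcal S$ contains a nonempty Zariski open subset $U$ of $\mathrm{GL}_2$.

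For any invertible $A$, the open sets $U$ and $AU^{-1}$ meet, so $A$ is a product of two members of $U$. Every rank one matrix is a product of invertible matrices and $\operatorname{diag}(1,0)$. This proves the claim.

Return to the standard basis, and take $f\in\mathcal F$ with a core of arity $n\ge3$. Applying invertible matrices to its variables gives a free signature whose core is $=_n$ or $\mathrm{ExactOne}_n$.

In the first case, $\sigma_z$ is a copy axis by Lemma 4.4, and it is also a weight axis. Apply Lemma 3.4 to $K(N)=ANA^\dagger$ with $A=[1,1,2]$. Here $h=[1,1,4]$, so the problem is #P-hard.

In the second case, modify the gadget for $\rho_{12}$. Insert $[0,1,0]$ on the edge for $x_3$, and insert $\Delta_0\otimes\Delta_0$ on the edges for $x_4,\dots,x_n$. The result is a nonzero multiple of $\mathrm{ExactOne}_4$. Note that $\mathrm{ExactOne}_2=[0,1,0]$. Joining copies of $\mathrm{ExactOne}_4$ through $[0,1,0]$ gives $\mathrm{ExactOne}_{2k}$ for every $k\ge2$. Applying the matrix $\Delta_0\mapsto\Delta_0$, $\Delta_1\mapsto\Delta_0+\Delta_1$ to one variable gives $[1,1,0,\dots,0]$ in every even arity.

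Given a plane graph without isolated vertices, draw a parallel copy of each edge and put $\Delta_0\otimes\Delta_0$ on the copy. All original vertices now have even degree. Place $[1,1,0,\dots,0]$ at each of them. The Holant value is the number of matchings of the given graph, and Theorem 2.5(c) applies. ∎

If $\delta$ is an axis with $\delta^{\mathsf T}=\pm\delta$, then $\delta$ is real or $\delta=\pm\sigma_y$. It is therefore diagonalized by a real orthogonal matrix or by $Z$. We call such a matrix a *standard basis* for $\delta$.

**Lemma 5.3.** *If there is exactly one weight axis, then Theorem 5.1 holds for $\mathcal F$.*

*Proof.* Let $\delta$ be the weight axis. By uniqueness, $\delta^{\mathsf T}=\pm\delta$. Let $T$ be a standard basis for $\delta$. Applying an invertible diagonal matrix to a variable of $\hat f$ keeps $f$ free. Call two strings *adjacent* if they differ in exactly one coordinate.

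**Claim 1.** *If $f$ is free and $M_i(f)$ has rank 2, then no two strings in the support of $\hat f$ differ only at coordinate $i$.*

Apply $\operatorname{diag}(1,s_j)$ to each variable $j\ne i$ of $\hat f$, with $s_j$ a positive rational. The resulting marginal $\rho_i$ is positive definite. It commutes with $\delta$, since otherwise it would give a second weight axis. Its off-diagonal entry in the basis $T$ is therefore zero:
$$\sum_w\hat f(0,w)\,\overline{\hat f(1,w)}\prod_{j\ne i}s_j^{2w_j}=0 .$$
This holds for all choices of the $s_j$, so every coefficient vanishes. This proves Claim 1.

Thus a transformed core $\hat g$ has no adjacent strings in its support. In particular, a binary $\hat g$ is diagonal or antidiagonal. It is then both a generalized equality and a weighted parity signature.

**Claim 2.** *If $g$ is a core of arity $n\ge3$, then $\hat g$ is a generalized equality, a weighted parity signature or a weighted exact-one signature.*

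Write $\hat g$ in one of the two forms of Lemma 4.3.

Suppose $\hat g$ is of GHZ type and $a_j(x)=0$ for some $j$ and $x$. Setting $x_j=x$ leaves a nonzero multiple of $\bigotimes_{i\ne j}b_i$. By Claim 1, every $b_i$ with $i\ne j$ is a pin. The same implication holds with $a$ and $b$ exchanged. Since $n\ge3$, if one of the $2n$ vectors is a pin then all of them are, and $\hat g$ is a generalized equality.

Suppose $\hat g$ is of W type and $a_j(x)=0$. Setting $x_j=x$ leaves a nonzero multiple of $\bigotimes_{i\ne j}a_i$, so all $a_i$ are pins. Let $\beta$ be the string that supports $\bigotimes_i a_i$. The support of $\hat g$ contains every neighbor of $\beta$ and no string farther from $\beta$. By Claim 1 it omits $\beta$. So $\hat g$ is a weighted exact-one signature.

In the remaining cases put $r_i(x)=b_i(x)/a_i(x)$, so that $r_i(0)\ne r_i(1)$. Then
$$\hat g(x)=\prod_i a_i(x_i)\cdot\Big(1+\prod_i r_i(x_i)\Big)\qquad\text{or}\qquad \hat g(x)=\prod_i a_i(x_i)\cdot\sum_i r_i(x_i).$$
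In the first formula no $r_i$ takes the value zero. In both formulas the last factor takes different values at adjacent strings. With Claim 1, it follows that exactly one of any two adjacent strings is a zero of $\hat g$. Hence the zeros form one parity class.

As $n\ge3$, there are zeros with any prescribed values of $x_i$ and $x_j$. Flipping both coordinates gives another zero.

In the first formula, the ratios $q_i=r_i(1)/r_i(0)$ therefore satisfy $q_iq_j=q_i/q_j=1$. Since $q_i\neq1$, all $q_i$ equal $-1$. The last factor is then 2 on the other parity class, and $\hat g$ is a weighted parity signature.

In the second formula, the differences $d_i=r_i(1)-r_i(0)$ satisfy $d_i+d_j=d_i-d_j=0$. This is impossible, because $d_i\ne0$. Claim 2 follows.

If all transformed cores of members of $\mathcal F$ are generalized equalities, then $T^{\mathsf T}T$ and all $\hat f$ lie in $\mathcal P$, and condition 1 holds. So fix $f\in\mathcal F$ whose transformed core is a weighted parity or weighted exact-one signature on $x_1,\dots,x_n$, with $n\ge3$.

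**Claim 3.** *If $u$ is a unary factor of a member of $\mathcal F$, then $\hat u$ is a pin.*

Suppose not. Apply $\operatorname{diag}(1,s)$ with $s\neq 0$, and then $\hat u\hat u^\dagger$, to the variable $x_n$ of $\hat f$. This gives a free signature, because $uu^\dagger\in\mathcal S$. The variable $x_n$ splits off, and the core is replaced by a combination of its two restrictions with both coefficients nonzero.

In the exact-one case, the new support on $x_1,\dots,x_{n-1}$ consists of one string and all its neighbors. In the parity case, the new function is $\prod_{i<n}t_i(x_i)$ times a constant $c_0$ on even strings and a constant $c_1$ on odd strings. Both constants are nonzero, and we can choose $s$ so that $c_0\ne\pm c_1$.

In either case $M_1$ has rank 2, and two support strings differ only at $x_1$. This contradicts Claim 1, and proves Claim 3.

If no transformed core of arity at least 3 in $\mathcal F$ is a generalized equality, then Claims 2 and 3 give condition 2.

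Otherwise $\delta$ is a copy axis by Lemma 4.4. Apply Lemma 3.4 with $K=\rho_{12}(f)^\sharp$. By (1),
$$h(x,y)=\operatorname{tr}\big(\rho_{12}(f)\,(\Pi_x\otimes\Pi_y^{\mathsf T})\big).$$
Transposition fixes or exchanges $\Pi_0$ and $\Pi_1$. So, up to exchanging columns,
$$h(x,y)=\sum_w|\hat f(x,y,w)|^2 .$$

In the exact-one case, $h$ has exactly one zero entry, so it is nonsingular. In the parity case, first rescale the variables so that $t_1=t_2=[1,1]$ and $t_j=[2,1]$ for $3\le j\le n$. Then $h$ is a positive multiple of $\begin{bmatrix}p&q\\q&p\end{bmatrix}$, where $p+q=5^{n-2}$ and $p-q=\pm3^{n-2}$. This matrix is nonsingular with positive entries. In both cases the planar problem is #P-hard. ∎

The last lemma completes the proof of Theorem 5.1.

**Lemma 5.4.** *If there is no weight axis, then $\mathrm{Holant}(\mathcal F)$ is in FP.*

*Proof.* Every positive definite binary signature in $\mathcal S$ is now scalar. So every invertible binary signature $N\in\mathcal S$ is a multiple of a unitary, since $NN^\dagger\in\mathcal S$. Also, $\rho_i(g)$ is scalar for every variable of the core $g$ of a free signature. Let $\Sigma$ be the set of copy axes.

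**Claim 4.** *Every core of arity $n\ge3$ is of GHZ type, with $a_i^\dagger b_i=0$ for all $i$.*

Suppose $g$ is of W type. At each variable choose an orthonormal basis whose first vector is parallel to $a_i$. In these bases $g$ is supported on strings of weight at most one. Since $\rho_i(g)$ is scalar, the strings with $x_i=1$ carry half of $\|g\|^2$. Summing over $i$ gives $n/2\le1$, a contradiction.

So $g=\alpha\bigotimes a_i+\beta\bigotimes b_i$ with unit vectors $a_i,b_i$. Put $\gamma_i=|a_i^\dagger b_i|<1$, and let $C$ be the matrix with columns $a_i,b_i$. Then $\rho_i(g)=CGC^\dagger$, where $G$ has diagonal entries $|\alpha|^2,|\beta|^2$ and off-diagonal entries of modulus $|\alpha\beta|\prod_{j\ne i}\gamma_j$.

As $\rho_i(g)$ is scalar, $G$ is proportional to $(C^\dagger C)^{-1}$. Therefore $|\alpha|=|\beta|$ and $\gamma_i=\prod_{j\ne i}\gamma_j$. The largest $\gamma_i$ satisfies $\gamma_i\le\gamma_i^{\,n-1}$, so it is zero. This proves Claim 4.

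By Lemma 4.4, the axes of all these vectors $a_i$ lie in $\Sigma$. In particular, $\Sigma$ is not empty.

**Claim 5.** *Distinct axes in $\Sigma$ are perpendicular.*

Suppose $\sigma,\tau\in\Sigma$ and $c=\langle\sigma,\tau\rangle$ satisfies $0<|c|<1$. The operator $E_\sigma E_\tau E_\sigma$ has eigenvalue 1 on $I$, eigenvalue $c^2$ on $\sigma$, and vanishes on their orthogonal complement. By Rule 2, $\mathcal S$ contains $N\mapsto I\operatorname{tr}N+s\sigma\operatorname{tr}(\sigma N)$ for every $s$. Its turn is $N\mapsto N+s\sigma N\sigma$. Composing this with $2E_\tau$ gives
$$N\mapsto N+\tau N\tau+s\sigma N\sigma+s\sigma\tau N\tau\sigma .$$
Turn this operator and apply it to $I$. By (1), the result is $2(I+sc\,\sigma\tau)\in\mathcal S$.

The eigenvalues of $\sigma\tau$ are $c\pm i\sqrt{1-c^2}$. Choose $s$ with $sc=i/2$. Then $I+sc\,\sigma\tau$ has eigenvalues
$$1\mp\tfrac12\sqrt{1-c^2}+\tfrac{i}{2}c,$$
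which are nonzero and have different moduli. So it is invertible but not a multiple of a unitary. This contradiction proves Claim 5.

**Claim 6.** *A binary core $B$ of a free signature is a multiple of a unitary, and conjugation by $B$ permutes $\Sigma$. The axis of a unary factor $u$ of a free signature is equal or perpendicular to each $\sigma\in\Sigma$.*

The marginal $BB^\dagger$ is scalar. Place the free signature and its conjugate on two parallel edges, and join their unary factors in pairs between the edges. This realizes a multiple of the operator $L(N)=BNB^\dagger$. Then $LE_\sigma L^\dagger$ is a nonzero multiple of $E_{B\sigma B^{-1}}$. So conjugation by $B$ maps the finite set $\Sigma$ injectively to itself.

For the second assertion, the matrix $E_\sigma(uu^\dagger)=\sum_x(u^\dagger\Pi_xu)\Pi_x$ is in $\mathcal S$. It must be singular or scalar. In the first case the axis of $u$ is $\sigma$, and in the second it is perpendicular to $\sigma$. This proves Claim 6.

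We now distinguish two cases.

*Case 1: $\Sigma=\{\sigma\}$.* Then $\sigma^{\mathsf T}=\pm\sigma$. Let $T$ be a standard basis for $\sigma$. By Claim 4, every core of arity at least 3 becomes a generalized equality. By Claim 6 and (2), every binary core becomes diagonal or antidiagonal. Hence $T^{\mathsf T}T$ and all $\hat f$ lie in $\mathcal P$.

*Case 2: $|\Sigma|\ge2$.* By Claim 5, $\Sigma$ lies in a unique triple $\Theta$ of mutually perpendicular axes. Transposition preserves $\Theta$, and so does conjugation by any binary core. By Claim 6, the axis of every unary factor lies in $\Theta$.

Choose a unitary $T$ whose conjugation action takes the three Pauli axes to $\Theta$. If $\sigma_y\in\Sigma$, we make a particular choice. Any other $\tau\in\Sigma$ is perpendicular to $\sigma_y$, hence real. We then take $T$ real orthogonal with $T\sigma_zT^{\mathsf T}=\tau$, so that $\widehat{E_\tau}$ is $=_4$.

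For $\theta\in\Theta$, the matrix $T^{\mathsf T}\theta\,\overline T=(T^\dagger\theta^{\mathsf T}T)^{\mathsf T}$ is a Pauli matrix up to sign. Thus $T^{\mathsf T}T$ is Clifford. By (2), every binary core becomes affine. Every unary factor becomes an eigenvector of a Pauli matrix, so it is also affine.

We show by induction on the arity that $\hat f\in\mathcal A$ for every free $f$. It remains to treat a core $g$ of arity $n\ge3$. By Claim 4, up to a scalar,
$$\hat g=(C_1\otimes\cdots\otimes C_n)\big(\Delta_0^{\otimes n}+c\,\Delta_1^{\otimes n}\big),$$
where the $C_l$ are Clifford matrices and $c\ne0$. We must prove that $c^4=1$. Let $a_l,b_l$ be the columns of $TC_l$.

Suppose first that $a_j^{\mathsf T}a_l\ne0$ for some $j\ne l$. The Clifford matrix $C_j^{\mathsf T}T^{\mathsf T}TC_l$ has diagonal entries $a_j^{\mathsf T}a_l$ and $b_j^{\mathsf T}b_l$. They have the same modulus, so their ratio $\omega=b_j^{\mathsf T}b_l/a_j^{\mathsf T}a_l$ is a fourth root of unity. Join the variables $x_j$ and $x_l$ of $f$. This gives a free signature of smaller arity, whose transform has the factor
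$$\Big(\bigotimes_{m\ne j,l}C_m\Big)\big(\Delta_0^{\otimes(n-2)}+\omega c\,\Delta_1^{\otimes(n-2)}\big).$$
By induction this factor is affine. Cancelling the $C_m$ gives $c^4=1$.

Suppose instead that $a_j^{\mathsf T}a_l=0$ for all $j\ne l$. The solutions $v$ of $v^{\mathsf T}a_l=0$ form a line, so $a_1,a_2,a_3$ are parallel and $a_1^{\mathsf T}a_1=0$. Their axis is therefore $\sigma_y$, and our particular choice of $T$ applies. For a common choice of sign, the first columns of $C_1,C_2,C_3$ are parallel to $(1,\pm i)$ and the second columns are parallel to $(1,\mp i)$.

Join the variables $x_1,x_2,x_3$ of $f$ to three edges of $E_\tau$. This gives a free signature of smaller arity, whose transform has the factor
$$(C'\otimes C_4\otimes\cdots\otimes C_n)\big(\Delta_0^{\otimes(n-2)}+c\,\Delta_1^{\otimes(n-2)}\big).$$
Here $C'$ is the entrywise product of $C_1$, $C_2$ and $C_3$, so it is affine. Its columns are nonzero multiples of $(1,\mp i)$ and $(1,\pm i)$. Hence $C'$ is invertible, and is a multiple of a Clifford matrix. Induction again gives $c^4=1$.

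So $T^{\mathsf T}T$ and all $\hat f$ lie in $\mathcal A$, and $\mathrm{Holant}(\mathcal F)$ is in FP. ∎

## References

[1] M. Backens. A full dichotomy for Holant$^c$, inspired by quantum computation. *SIAM J. Comput.* 50, 2021.

[2] J.-Y. Cai and Z. Fu. Holographic algorithm with matchgates is universal for planar #CSP over Boolean domain. arXiv:1603.07046.

[3] J.-Y. Cai, Z. Fu, H. Guo and T. Williams. A Holant dichotomy: Is the FKT algorithm universal? *FOCS* 2015. arXiv:1505.02993.

[4] J.-Y. Cai, Z. Fu and S. Shao. From Holant to quantum entanglement and back. *ICALP* 2020.

[5] J.-Y. Cai, Z. Fu and S. Shao. New planar P-time computable six-vertex models and a complete complexity classification. *SODA* 2021.

[6] J.-Y. Cai, H. Guo and T. Williams. Clifford gates in the Holant framework. *Theoret. Comput. Sci.* 745, 2018.

[7] J.-Y. Cai, M. Kowalczyk and T. Williams. Gadgets and anti-gadgets leading to a complexity dichotomy. arXiv:1108.3383.

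[8] J.-Y. Cai, P. Lu and M. Xia. Holographic algorithms with matchgates capture precisely tractable planar #CSP. *SIAM J. Comput.* 46, 2017. Numbering follows arXiv:1008.0683.

[9] J.-Y. Cai, P. Lu and M. Xia. The complexity of complex weighted Boolean #CSP. *J. Comput. System Sci.* 80, 2014.

[10] W. Dür, G. Vidal and J. I. Cirac. Three qubits can be entangled in two inequivalent ways. *Phys. Rev. A* 62, 2000.

[11] A. Fan, J.-Y. Cai, S. Shao and Z. Tang. New planar algorithms and a full complexity classification of the eight-vertex model. arXiv:2602.11292.

[12] J. Guan, S. Shao and Z. Tang. A dichotomy for Boolean complex Holant problems with conjugate-closed signature sets. arXiv:2609.13132.

[13] H. Guo and T. Williams. The complexity of planar Boolean #CSP with complex weights. arXiv:1212.2284.

[14] J. Jelisiejew, J. M. Landsberg and A. Pal. Concise tensors of minimal border rank. *Math. Ann.* 388, 2024.

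[15] M. Jerrum. Two-dimensional monomer-dimer systems are computationally intractable. *J. Stat. Phys.* 48, 1987. Erratum, 59, 1990.

[16] P. W. Kasteleyn. Graph theory and crystal physics. In *Graph Theory and Theoretical Physics*, Academic Press, 1967.

[17] M. Las Vergnas. On the evaluation at (3,3) of the Tutte polynomial of a graph. *J. Combin. Theory Ser. B* 45, 1988.

[18] C. Liu, B. Meng and J. Wang. A full complexity dichotomy for complex-valued Boolean Holant problems. arXiv:2610.00081.

[19] B. Meng and Y. Pan. Matchgate signatures under variable permutations. arXiv:2503.21194.

[20] S. Shao and J.-Y. Cai. A dichotomy for real Boolean Holant problems. *FOCS* 2020. arXiv:2005.07906.

[21] S. Vadhan. The complexity of counting in sparse, regular, and planar graphs. *SIAM J. Comput.* 31, 2001.

[22] L. G. Valiant. Holographic algorithms. *SIAM J. Comput.* 37, 2008.

[23] D. Vertigan. The computational complexity of Tutte invariants for planar graphs. *SIAM J. Comput.* 35, 2005.
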